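\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\F}{\mathbb F}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fl}{\mathfrak l}
\newcommand{\ba}{{\boldsymbol\alpha}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\Tr}{Tr}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{lem}[thrm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thrm]{Definition}
\newtheorem{rem}[thrm]{Remark}
\numberwithin{equation}{section}

\title{The Second Term in Cilleruelo's Asymptotic over Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f\in\F_q[T][X]$ be irreducible of degree $d\ge2$, and let $L_f(n)$ be the least common multiple of its values at the monic polynomials of degree $n$. Entin and Landsberg conjectured that $\deg L_f(n)\sim c_f(d-1)nq^n$. We determine the next term. For separable $f$ and fixed $q\ge q_0(d)$ we prove
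$$\deg L_f(n)=c_f(d-1)nq^n+B_f(n)q^n+O(q^{(1-\delta)n}),$$
where $B_f$ is periodic and $\delta>0$ depends only on $d$. For arbitrary $q$ we obtain the main term with error $O(\sqrt{n\log n}\,q^n)$, apart from some polynomials whose degree is divisible by the characteristic.
\end{abstract}

\maketitle

\section{Introduction}

One form of the prime number theorem, going back to Chebyshev, is $\log\lcm(1,\ldots,N)\sim N$. For an irreducible $f\in\mathbb Z[X]$ of degree $d\ge2$, Cilleruelo \cite{Cil} predicted that $\log\lcm(f(1),\ldots,f(N))\sim(d-1)N\log N$. For $d=2$ he proved the sharper formula
\begin{equation}\label{eq:cil}
\log\lcm(f(1),\ldots,f(N))=N\log N+B_fN+o(N),
\end{equation}
using the equidistribution of roots of quadratic congruences to prime moduli \cite{DFI,Toth}. In higher degree, lower bounds were given by Maynard and Rudnick \cite{MR} and Sah \cite{Sah}, with improvements for particular classes by Entin \cite{Ent} and Technau \cite{Tec}. Rudnick and Zehavi \cite{RZ} proved the prediction on average. Viglino \cite{Vig} gives a conditional version of (\ref{eq:cil}) over number fields. Our subject is the analogue of (\ref{eq:cil}) over $\F_q[T]$, in every degree.

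\medskip\noindent{\bf Convention.} Both $q$ and $f$ are fixed, and $n$ is large. Implied constants may depend on $q$ and $f$. The letter $C$ denotes a constant, not always the same, that depends \emph{only on $d$}.

\subsection{The problem over function fields}
Let $q$ be a power of the prime $p$, and let $f=\sum_{i=0}^df_iX^i\in\F_q[T][X]$ be irreducible of degree $d\ge2$. Write $M_n$ for the set of monic polynomials of degree $n$, and put
$$L_f(n)=\lcm(f(Q):Q\in M_n),\qquad V_f=\{g\in\F_q[T]:f(X+g)=f(X)\},$$
and $c_f=1/|V_f|$. Correcting a conjecture of Leumi \cite{Leu}, Entin and Landsberg \cite{EL} conjectured that
\begin{equation}\label{eq:conj}
\deg L_f(n)\sim c_f(d-1)nq^n.
\end{equation}
They proved the upper bound in (\ref{eq:conj}) and the lower bound $(\frac{d-1}d-o(1))nq^n$, which they improved to $(1-o(1))nq^n$ when $p\nmid d$ or $f_d\nmid f_{d-1}$. They proved (\ref{eq:conj}) itself when $f(X)-f(Y)$ splits into linear factors.

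Our main result refines (\ref{eq:conj}) to a two-term formula with a power saving.

\begin{thrm}\label{thm:main}
For every $d\ge2$ there are $q_0(d)$ and $\delta=\delta(d)>0$ with the following property. If $q\ge q_0(d)$ and $f$ is irreducible and separable of degree $d$, then there is a periodic function $B_f:\mathbb Z\to\mathbb R$ such that
$$\deg L_f(n)=c_f(d-1)nq^n+B_f(n)q^n+O(q^{(1-\delta)n}).$$
The same formula holds for the degree of the radical of $L_f(n)$.
\end{thrm}

There is no condition on the characteristic or on the Galois group. The function $B_f$ is given by (\ref{eq:B}) below, and for a typical $f$ it is a constant with a simple form. Let $\rho_f(M)$ be the number of roots of $f$ modulo $M$.

\begin{thrm}\label{thm:Sd}
In Theorem \ref{thm:main}, suppose that $f$ is monic, that $p\nmid d$, and that $f$ has Galois group $S_d$ over $\overline{\F}_q(T)$. Then
$$B_f(n)=-a_f+\frac q{q-1}\sum_{j=1}^d\frac{(-1)^{j-1}}{j!}-\sum_{j=2}^{d-1}\frac{(-1)^j}{j!\,(q^{j-1}-1)},$$
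where, with $P$ running over monic primes,
$$a_f=\lim_{n\to\infty}\Big(\sum_{\deg P\le n}\deg P\sum_{k\ge1}\frac{\rho_f(P^k)}{q^{k\deg P}}-n\Big).$$
\end{thrm}

Theorems \ref{thm:main} and \ref{thm:Sd} are proved in Section \ref{sec:second}. For small $q$, a different method saves almost a factor $\sqrt n$ over the main term.

\begin{thrm}\label{thm:allq}
Let $q$ be arbitrary and let $f$ be irreducible and separable of degree $d\ge2$. Suppose that $p\nmid d$, or that the differences of the roots of $f$ are not all proportional over $\F_q(T)$. Then
$$\deg L_f(n)=c_f(d-1)nq^n+O\big(\sqrt{n\log n}\;q^n\big).$$
\end{thrm}

Theorem \ref{thm:allq} is proved in Section \ref{sec:allq}, independently of Sections \ref{sec:div}--\ref{sec:second}.

\begin{rem}
We expect the formula of Theorem \ref{thm:main} to hold for every $q$, but we have not proved this. Inseparable polynomials are not treated here.
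\end{rem}

We now describe what the proofs take from earlier work. The second term depends on the joint distribution of the roots of $f$ modulo primes of degree slightly above $n$. As in \cite{DFI}, we reduce this to linear and bilinear sums. We turn those into incomplete Kloosterman-type sums, an idea used by Hooley \cite{Hoo} for a cubic; see Welsh \cite{Wel} for parametrizations of roots in higher degree. Here the residue theorem does the conversion. The resulting sums are bounded by a theorem of Sawin and Shusterman \cite{SS}, who suggest that such bounds might apply to congruences of any degree. Much larger primes are handled by a tangent space computation.

For Theorem \ref{thm:allq} we bound the number of common zeros of two values of a Carlitz polynomial by Stepanov's method \cite{Bom}; compare the gcd estimates of Corvaja and Zannier \cite{CZ}. The auxiliary polynomial has Hasse derivatives as extra variables. This device, together with the reversed Taylor expansion, comes from the work of Brakensiek, Chen, Putterman, Zhang and Zheng \cite{BCPZZ} on list decoding. The main additional step is the non-vanishing statement in Lemma \ref{lem:nonzero}.

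\section{Preliminaries}

\subsection{Notation}
From now on $f$ is irreducible and separable. Put $A=\F_q[T]$ and $K=\F_q(T)$, and let $A_{<k}$ be the space of polynomials of degree less than $k$. We write $|Q|=q^{\deg Q}$. For $y$ algebraic over $K$, $|y|_\infty$ is the largest value at $y$ of an extension of $|\cdot|$. Degrees of divisors are taken over $\F_q$. We fix a nontrivial additive character $\psi$ of $\F_q$. For the Riemann--Roch and Chebotarev theorems see \cite{Ros}.

For a monic prime $P$, let $\alpha_P$ and $\beta_P$ be its exponents in $\prod_{Q\in M_n}f(Q)$ and in $L_f(n)$, and put
$$\lambda_P=|\{Q\in M_n:P\mid f(Q)\}|,\qquad \vartheta_P=c_f\lambda_P-\one_{\lambda_P>0}.$$

\subsection{Repeated primes}
Write $Q_1\sim Q_2$ if $Q_1-Q_2\in V_f$. Call $P$ \emph{repeated} if it divides $f(Q_1)$ and $f(Q_2)$ for some $Q_1\not\sim Q_2$ in $M_n$. The numbers $c_f\alpha_P-\beta_P$ and $\vartheta_P$ are nonnegative and vanish unless $P$ is repeated. They are $O(1)$ when $\deg P>n$. Call a pair of roots $\alpha,\beta$ of $f$ \emph{independent} if $1,\alpha,\beta$ are linearly independent over $K$.

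\begin{lem}\label{lem:indep}
There is $k_0=k_0(f)$ with the following property. Let $Q_1\not\sim Q_2$ in $M_n$ be congruent to roots $\alpha,\beta$ of $f$ modulo a place of the splitting field above $P$, where $\deg P>n+k_0$. Then the pair $\alpha,\beta$ is independent.
\end{lem}

\begin{proof}
Otherwise $\beta=\zeta\alpha+c$, with $\zeta\in K^\times$ and $c\in K$ from a finite list. The numerator of $Q_2-\zeta Q_1-c$ has degree at most $n+O(1)$ and is divisible by $P$, so it is zero. By irreducibility $f(\zeta X+c)=\zeta^df(X)$. Thus $X\mapsto\zeta X+c$ permutes the roots and has finite order, so $\zeta\in\F_q$. Since $Q_1,Q_2$ are monic of large degree, $\zeta=1$. Then $Q_2-Q_1=c\in V_f$, a contradiction.
\end{proof}

\subsection{Two estimates}
The exponential factors in the next two statements are the only reason why $q$ must be large in Theorem \ref{thm:main}.

\begin{lem}\label{lem:bezout}
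Let $\mathcal X$ be an open subset of a closed subset of $\overline{\F}_q^{\,N}$ defined by equations of degree at most $D$. Then $\mathcal X$ has at most $D^Nq^{\dim\mathcal X}$ points in $\F_q^N$.
\end{lem}

\begin{proof}
By B\'ezout's inequality, the degrees of the components of the closed set sum to at most $D^N$. An irreducible affine variety of degree $D'$ and dimension $k$ has at most $D'q^k$ points in $\F_q^N$.
\end{proof}

\begin{thrm}[Sawin--Shusterman]\label{thm:SS}
Let $W\in A$ be squarefree. For each $P\mid W$ let $R_P\in(A/P)(X)$ be nonzero, vanish at infinity, and have at most $r$ poles over the algebraic closure, all simple. Put $t_P(z)=\psi(\Tr_{(A/P)/\F_q}R_P(z))$, with $t_P=0$ at the poles. Then for $0\le k\le\deg W$,
$$\Big|\sum_{z\in A_{<k}}\prod_{P\mid W}t_P(z)\Big|\le q^{(k+1)/2}(2r+2)^{\deg W}.$$
\end{thrm}

This is \cite[Theorem 1.3]{SS} for the Artin--Schreier sheaves of the $R_P$, extended by zero. They have rank one, weight zero and conductor at most $2r$. They are unramified at infinity and ramified at a finite point, so the hypotheses there hold.

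\section{Exponential sums over divisors}\label{sec:div}

In this section and the next we fix a separable extension $L/K$ of degree $r$, with $2\le r\le d!$. Implied constants may also depend on $L$. Let $\mathcal O$ be the integral closure of $A$ in $L$, and fix $\theta\in\mathcal O$ with $L=K(\theta)$.

There are finitely many divisor classes modulo the class of the polar divisor $(T)_\infty$. Fix effective representatives for them, supported on finite places. Let $S$ be a finite set of primes of $A$ containing those below these representatives and those dividing $f_d\disc\theta$. A subscript $S$ means that these primes are inverted, so $\mathcal O_S=A_S[\theta]$.

\begin{defn}
An effective divisor $\fb$ of $L$ is \emph{simple} if it avoids the places above $S$ and $\infty$, and its places have residue degree one over $K$ and lie above distinct primes.
\end{defn}

If $\fb$ is simple with monic norm $b$, then $\mathcal O/\fb=A/b$. For $\gamma\in L$ regular at $\fb$, let $\nu_\fb(\gamma)\in A_{<\deg b}$ be its residue. Let $\gamma[\fb]\in\F_q$ be the coefficient of $T^{\deg b-1}$ in $\nu_\fb(\gamma)$. If $\res_\fp$ denotes the residue followed by the trace to $\F_q$, then
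\begin{equation}\label{eq:res}
\gamma[\fb]=\sum_{\fp\mid\fb}\res_\fp\frac{\gamma\,dT}{b}.
\end{equation}

\begin{prop}\label{prop:I}
There are $\epsilon,\eta>0$ depending only on $d$ such that the following holds for $q\ge q_0(d)$. Let $0\ne W\in A$ have degree at most $3m$ and no square divisor of degree greater than $\epsilon m$. Let $\gamma\in W^{-1}\mathcal O\setminus K$ satisfy $|\gamma|_\infty\le q^{\epsilon m}$. Let $Z$ be a set of places dividing $W$ that contains all finite poles of $\gamma$ not above $S$. Then, uniformly in these data,
$$\sum_{\substack{\fb\text{ simple},\ \deg\fb=m\\ \fb\text{ avoids }Z}}\psi(\gamma[\fb])\ll q^{(1-\eta)m}.$$
\end{prop}

We take $m$ large. The number $\epsilon$ is small and is fixed at the end of the proof; the constants $C$ do not depend on it.

It suffices to treat one divisor class. Represent it by $D=e(T)_\infty+D_1$, with $D_1$ one of the fixed representatives, so that $e=m/r+O(1)$. For $0\ne g\in H^0(D)$ put $\fb(g)=\operatorname{div}g+D$. Let $F(g)=\psi(\gamma[\fb(g)])$ if $\fb(g)$ occurs in the sum, and let $F(g)=0$ for all other $g\in H^0(D)$. Put $s=\lfloor e/2\rfloor$. Since $A_{<s}\subset H^0(D)$, it is enough to show that
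\begin{equation}\label{eq:line}
\sum_{z\in A_{<s}}F(g+z)\ll q^{s-\eta m}
\end{equation}
for all but a proportion $O(q^{-\eta m})$ of the $g\in H^0(D)$.

Write $y_1=y,y_2,\ldots,y_r$ for the conjugates of $y\in L$. We have
$$\disc g=\prod_{i<j}(g_i-g_j)^2=I(g)^2\disc\theta,$$
where $I(g)\in A_S$ is a form of degree $\binom r2$ in the coordinates of $g$. Put
$$W^*=W\prod_{(i,j):\,\gamma_i\ne\gamma_j}(W\gamma_i-W\gamma_j).$$
This is a nonzero element of $A$ of degree at most $Cm$. Call $g$ \emph{typical} if
\begin{enumerate}
\item[(a)] $|g_i-g_j|\ge q^{e-\epsilon m}$ for all $i\ne j$ and every extension of $|\cdot|$;
\item[(b)] the part of the numerator of $\disc g$ composed of primes in $S$ or dividing $W^*$ has degree at most $\epsilon m$;
\item[(c)] no $M\in A$ prime to $S$ with $\deg M>\epsilon m$ satisfies $M^2\mid I(g)$.
\end{enumerate}

\begin{lem}\label{lem:typ}
The proportion of $g\in H^0(D)$ that are not typical is $O(C^mq^{-\epsilon m/(2r^2)})$.
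\end{lem}

\begin{proof}
The space $H^0(D)$ contains $A_{<e'}\theta$ for some $e'=e-O(1)$. For given $i,j$ and a given absolute value, the $g$ violating (a) form a subspace. Intersecting it with $A_{<e'}\theta$ shows that its codimension is at least $\epsilon m-O(1)$.

Suppose that (a) holds and (b) fails, and let $M$ be the part in question. For each $P\mid M$, extend $v_P$ to the Galois closure. Some pair then satisfies $v_P(g_i-g_j)\ge v_P(M)/r^2$. Only $O(m/\log m)$ primes are available and $\deg M\le Cm$, so there are $q^{o(m)}$ choices for $M$ and the pairs. Each choice defines a subspace. If $z\theta$ lies in it, with $z\in A_{<e'}$, then $z$ is divisible by a fixed polynomial of degree at least $\epsilon m/r^2-O(1)$. So the codimension is at least $\epsilon m/r^2-O(1)$.

For (c) we work over $\overline{\F}_q$. Let $\xi$ be a root of $M$ of multiplicity $w$, and regard the $g_i$ as the $r$ branches of $g$ in $\overline{\F}_q[[T-\xi]]$. The orders of the $g_i-g_j$ with $i<j$ sum to at least $2w$. So $g$ satisfies $k_\xi=\max(2,\lceil w/r^2\rceil)$ independent linear conditions modulo $(T-\xi)^{k_\xi}$: either one difference vanishes to order $k_\xi$, or $k_\xi=2$ and two differences vanish.

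By dropping points and lowering the $k_\xi$, while keeping $k_\xi\ge2$, we may arrange that $\sum k_\xi=\epsilon m/r^2+O(1)$. By Riemann--Roch the conditions are then independent on $H^0(D)\otimes\overline{\F}_q$. The points $\xi$ supply at most $\frac12\sum k_\xi$ parameters. Hence these $g$ lie in a set of codimension at least $\epsilon m/(2r^2)-O(1)$.

Clear the fixed denominator of $I$. For each value of $\deg M$, consider the triples $(g,M,M')$ with $I(g)=M^2M'\ne0$ and $M$ monic and prime to $S$. Their projection to $g$ has finite fibres, and Lemma \ref{lem:bezout} gives the bound.
\end{proof}

\begin{lem}\label{lem:factor}
Let $g$ be typical, and suppose that $\fb(g)$ avoids the infinite places. Then for $z\in A_{<s}$,
$$F(g+z)=F_0(z)\prod_{P\mid W_1}\one_{z\bmod P\notin E_P}\prod_{P\mid W_2}t_P(z).$$
Here $|F_0|\le1$, and $F_0$ is periodic modulo some $W_0$ of degree at most $C\epsilon m$. The polynomial $W_1$ is squarefree, prime to $W_0$ and of degree at most $Cm$, and $|E_P|\le r$. Finally $W_2\mid W_1$, $\deg W_2\ge e-C\epsilon m$, and the $t_P$ are as in Theorem \ref{thm:SS}.
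\end{lem}

\begin{proof}
Adding $z$ does not change the leading terms of $g$ at infinity. So the monic norm of $\fb(g+z)$ is $a_0N_{L/K}(g+z)$, where $a_0\in A$ is an $S$-unit from a finite list, independent of $z$. Put $\Delta=\prod_{i\ge2}(g_i-g)\in\mathcal O_S$. Then
$$N_{L/K}(g+z)=(g+z)\Delta_z,\qquad\Delta_z\equiv\Delta\pmod{(g+z)\mathcal O_S}.$$
Let $\fp$ be a zero of $g+z$ above $P\notin S$. By the formula for the valuation of a norm, $\Delta_z$ is a unit at $\fp$ exactly when $\fp$ has residue degree one and is the only zero above $P$.

Let $\Omega$ consist of $Z$, the zeros of $\Delta$, and the places above $S$ and $\infty$. We have shown that $\fb(g+z)$ occurs in the sum if and only if it avoids $\Omega$. In that case the congruence lets us replace $\Delta_z$ by $\Delta$ in (\ref{eq:res}), and the residue theorem gives
$$\gamma[\fb(g+z)]=-\sum_{\fp\in\Omega}\res_\fp\frac{\gamma\,dT}{a_0\Delta\,(g+z)}.$$
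By (a) and the bound on $|\gamma|_\infty$, this form is regular at infinity. Group the other places of $\Omega$ by the prime below them. This gives $F(g+z)=\prod_PF_P(z)$, where $F_P$ includes the condition that $\fb(g+z)$ avoids the places of $\Omega$ above $P$.

Let $F_0$ be the product of the $F_P$ for which $P\in S$ or $P^2\mid WI(g)$. The avoidance condition depends only on $z\bmod P$, and when it holds, $1/(g+z)$ is regular at the places concerned. So $F_P$ is periodic modulo $P^{k}$, where $k=1+v_P(W)+|v_P(\disc g)|$, increased by $O(1)$ if $P\in S$. By (b), (c) and the hypothesis on $W$, the product $W_0$ of these periods has degree at most $C\epsilon m$.

Let $W_1$ be the product of the remaining primes dividing $WI(g)$. Above such a prime $P$, the poles of $\gamma/\Delta$ are simple. With $\xi=T\bmod P$, and summing over the branches at $\xi$, put
$$R_P(X)=-\sum_{i=1}^r\frac{1}{X+g_i(\xi)}\operatorname{Res}_{T=\xi}\frac{\gamma_i\,dT}{a_0\prod_{l\ne i}(g_l-g_i)}\in(A/P)(X).$$
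Then $F_P(z)=\psi(\Tr R_P(z))$, except that $F_P$ vanishes on a set $E_P$ of at most $r$ classes, which includes the poles in $A/P$. Let $W_2$ be the product of the $P\mid W_1$ with $R_P\ne0$.

It remains to bound $\deg W_2$ from below. Suppose that $P\mid W_1$ and $P\nmid W^*$. Then $P$ divides $I(g)$ exactly once, so exactly one pair of branches $g_i,g_j$ meets at $\xi$, and
$$R_P(X)=c\,\frac{(\gamma_i-\gamma_j)(\xi)}{X+g_i(\xi)},\qquad c\ne0.$$
This is nonzero if $\gamma_i\ne\gamma_j$, that is, if $P$ divides $\Pi=\prod_{(i,j):\,\gamma_i\ne\gamma_j}(g_i-g_j)$. Since $\gamma\notin K$, (a) gives $\deg\Pi\ge2(e-\epsilon m)$. Also $\Pi$ divides $\disc g$, up to a bounded factor supported on $S$. By (b) and (c), the primes that lie in $S$, divide $W^*$, or divide $I(g)$ twice account for degree at most $C\epsilon m$. Every other prime factor of $\Pi$ has exponent two and divides $W_2$.
\end{proof}

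\begin{proof}[Proof of Proposition \ref{prop:I}]
We prove (\ref{eq:line}) for typical $g$. If $\fb(g)$ contains an infinite place, every term is zero. Otherwise apply Lemma \ref{lem:factor} and expand each indicator as $1-\sum_{x\in E_P}\one_{z\equiv x}$. This gives $q^{o(m)}$ sums, each over a residue class modulo some $M\mid W_1$.

If $\deg M>\epsilon m$, such a sum is trivially at most $q^{s-\epsilon m}$. Otherwise split it into classes $z=z_0+W_0Mz'$. Apply Theorem \ref{thm:SS} to the sum over $z'$, with modulus $W_2/(W_2,M)$. For small $\epsilon$ this modulus has degree at least $s$, and $\deg W_0M\le s$. The left side of (\ref{eq:line}) is therefore
$$\ll q^{o(m)}\big(q^{s-\epsilon m}+C^mq^{s/2+C\epsilon m}\big).$$
Since $s=m/(2r)+O(1)$, we obtain (\ref{eq:line}) by taking first $\epsilon$ small and then $q$ large in terms of $d$. Lemma \ref{lem:typ} disposes of the other $g$.
\end{proof}

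\section{Exponential sums over primes}

\begin{prop}\label{prop:primes}
There is $\eta_1=\eta_1(d)\in(0,1/2)$ such that for $q\ge q_0(d)$,
$$\sum_{\fp\text{ simple},\ \deg\fp=m}\psi(\gamma[\fp])\ll q^{(1-\eta_1)m}$$
uniformly for $\gamma\in f_d^{-1}\mathcal O\setminus K$ with $|\gamma|_\infty\le q^{\eta_1m}$. The sum is over places $\fp$ of $L$.
\end{prop}

\begin{proof}
For an ideal $\fb$ of $\mathcal O_S$, put $F(\fb)=\psi(\gamma[\fb])$ if $\fb$ is simple, and $F(\fb)=0$ otherwise. Proper prime powers are negligible, so it suffices to bound $\sum_{\deg\fb=m}\Lambda(\fb)F(\fb)$, where $\Lambda(\fp^k)=\deg\fp$.

Put $u=\lfloor\epsilon m/10\rfloor$. With subscripts restricting the degree, Vaughan's identity reads
$$\Lambda=\Lambda_{\le u}+\mu_{\le u}*\deg-\mu_{\le u}*\Lambda_{\le u}*1+\mu_{>u}*\Lambda_{>u}*1.$$
It leaves $O(m)$ sums
$$\Sigma=\sum_{\deg\fa=m_1}\ \sum_{\deg\fb=m_2}x_\fa y_\fb F(\fa\fb),\qquad m_1+m_2=m,\quad x_\fa,y_\fb\ll q^{o(m)}.$$
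In each of them, either $m_1\le2u$ and $y_\fb=1$, or $u<m_1\le m_2$.

Only simple $\fa$ contribute. Let $a$ be the norm of $\fa$, and let $Z_\fa$ be the set of places dividing $a$ but not $\fa$. Then $\fa\fb$ is simple exactly when $\fb$ is simple and avoids $Z_\fa$. Put $\gamma_\fa=(\gamma-\nu_\fa(\gamma))/a$. Its finite poles not above $S$ lie in $Z_\fa$, and $|\gamma_\fa|_\infty\le\max(1,|\gamma|_\infty)$. Since $\nu_{\fa\fb}(\gamma)=\nu_\fa(\gamma)+a\,\nu_\fb(\gamma_\fa)$, we have
$$\gamma[\fa\fb]=\gamma_\fa[\fb].$$
For sums of the first kind, Proposition \ref{prop:I} with $W=f_da$ gives $\Sigma\ll q^{m-\eta m/2+o(m)}$, provided that $\eta_1\le\epsilon/2$.

For sums of the second kind, the Cauchy--Schwarz inequality gives
$$|\Sigma|^2\ll q^{m_2+o(m)}\sum_{\fa,\fa'}\Big|\sum_\fb\psi\big((\gamma_\fa-\gamma_{\fa'})[\fb]\big)\Big|,$$
where $\fb$ is simple of degree $m_2$ and avoids $Z_\fa\cup Z_{\fa'}$. There are $O(q^{2m_1-u+o(m)})$ pairs for which $aa'$ has a square divisor of degree at least $2u$. These include all pairs with $a=a'$, and we bound them trivially. For the other pairs $\gamma_\fa-\gamma_{\fa'}\notin K$, and Proposition \ref{prop:I} applies with $W=f_daa'$. Hence $|\Sigma|^2\ll q^{2m+o(m)}(q^{-u}+q^{-\eta m/2})$.
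\end{proof}

\section{Large primes}

We first need a quantitative form, for large $q$, of Poonen's estimate \cite{Poo} for large square factors.

\begin{lem}\label{lem:square}
The number of $Q\in M_n$ such that $P^2\mid f(Q)$ for some prime $P$ of degree greater than $n/2$ is $O(C^nq^{n/2})$.
\end{lem}

\begin{proof}
Fix $\deg P$. Over $\overline{\F}_q$, consider the triples $(Q,P,H)$ with $f(Q)=P^2H$, where $Q$ is monic of degree $n$, and $P$ is monic, squarefree and prime to $f_d\disc f$. At each root $\xi$ of $P$, the polynomial $Q$ agrees modulo $(T-\xi)^2$ with one of the $d$ roots of $f$ in $\overline{\F}_q[[T-\xi]]$. So $\lceil n/2\rceil$ roots of $P$ determine $Q$, and hence the triple, up to finitely many choices. The dimension is thus at most $\lceil n/2\rceil$. Apply Lemma \ref{lem:bezout} and sum over the $O(n)$ degrees.
\end{proof}

\begin{prop}\label{prop:tail}
Let $c=1/(8d^2)$ and $0<\delta_1\le c$. The number of repeated primes of degree at least $(1+\delta_1)n$ is $O(C^nq^{(1-\delta_1)n})$.
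\end{prop}

\begin{proof}
Fix the degree $m\le dn+\deg f_d$. By Lemma \ref{lem:indep}, we may fix an independent pair $\alpha,\beta$ and count primes $P$ for which $Q_1\equiv\alpha$ and $Q_2\equiv\beta$ at a place above $P$, for some $Q_1,Q_2\in M_n$. By Lemma \ref{lem:square} we may assume that $P^2\nmid f(Q_1)$.

Let $Y$ be the curve over $\overline{\F}_q$ with coordinate ring $A[(f_d\disc f)^{-1},\alpha,\beta]\otimes\overline{\F}_q$. It is a union of connected components of the curve $f(X_1)=f(X_2)=0$, $f_d\disc f\ne0$, which is \'etale over the $T$-line. Frobenius permutes the $\ell\le d^2$ components of $Y$ cyclically.

Let $\mathcal X$ be the set of triples $(Q_1,Q_2,P)$ of monic polynomials over $\overline{\F}_q$, of degrees $n,n,m$, with the following properties. The polynomial $P$ is squarefree. For each root $\xi$ of $P$, the point $x=(\xi,Q_1(\xi),Q_2(\xi))$ lies on $Y$ and is a simple zero of $Q_1-\alpha$. Each component of $Y$ contains $m/\ell$ of these points.

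Each prime being counted gives an $\F_q$-point of $\mathcal X$. After adjoining cofactors $H_i$, the set $\mathcal X$ is open in the set defined by $f(Q_i)=PH_i$ for $i=1,2$. By Lemma \ref{lem:bezout} it suffices to prove
\begin{equation}\label{eq:dim}
\dim\mathcal X\le\max(2n-m,(1-c)n)+O(1).
\end{equation}

Write $'$ for $d/dT$. At each $x$, a tangent vector to $\mathcal X$ satisfies
$$\dot Q_1(\xi)+(Q_1-\alpha)'(x)\,\dot\xi=0,\qquad \dot Q_2(\xi)+(Q_2-\beta)'(x)\,\dot\xi=0.$$
It is therefore determined by $(\dot Q_1,\dot Q_2)$. This vector has degree less than $n$ and lies in the lattice
$$\{(y_1,y_2)\in\overline{\F}_q[T]^2:\ y_1(\xi)(Q_2-\beta)'(x)=y_2(\xi)(Q_1-\alpha)'(x)\text{ for all }x\}.$$
The lattice has codimension $m$, so it has a reduced basis of degrees $s_1\le s_2$ with $s_1+s_2=m$. The tangent space thus has dimension at most $\max(2n-m,n-s_1,0)$. This proves (\ref{eq:dim}) on the locus where $s_1>cn$.

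At the other points the lattice contains a nonzero $y=(y_1,y_2)$ of degree at most $cn$, which depends on at most $2cn+2$ parameters. Put $R=y_1Q_2-y_2Q_1$. The function
$$h=R-(y_1\beta-y_2\alpha)=y_1(Q_2-\beta)-y_2(Q_1-\alpha)$$
vanishes to order at least two at each $x$. By independence it is not identically zero on $Y$.

Suppose first that $h$ vanishes identically on no component. Since $\deg R\le(1+c)n$, the polynomial $R$ is determined by $y$ and $(1+c)n/2+O(1)$ of the points $x$. Given $y$ and $R$, there are finitely many choices for all the points $x$, and these determine the triple. This locus has dimension at most $(1+5c)n/2+O(1)$.

Suppose next that $h$ vanishes identically on some component. Then $y$ determines $R$ up to finitely many choices, and hence also the $m/\ell$ points on a component where $h\ne0$. This leaves at most $n-n/d^2$ parameters for $Q_1$, and $Q_1$ determines the triple up to finitely many choices. This locus has dimension at most $(1-6c)n+O(1)$. Both bounds imply (\ref{eq:dim}).
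\end{proof}

\section{The second term}\label{sec:second}

In this section $q\ge q_0(d)$. Put $\delta_1=\min(\eta_1/2,1/(8d^2))$. Let $\ba=(\alpha_1,\ldots,\alpha_j)$ be a tuple of distinct roots of $f$. Denote by $N_\ba(n,k)$ the number of simple places $\fp$ of $K(\ba)$ of degree $n+k$ such that $\nu_\fp(\alpha_i)\in M_n$ for all $i$.

\begin{lem}\label{lem:medium}
There are bounded functions $\pi_\ba(n,k)$, defined for all $k\ge1$ and periodic in $n$ with a period independent of $k$, such that for $1\le k\le\delta_1n$ and $m=n+k$,
$$mN_\ba(n,k)=\pi_\ba(n,k)q^m+O(mq^{(1-\eta_1)m}).$$
If $\ba$ is an independent pair, then $\pi_\ba(n,k)\ll q^{-2k}$.
\end{lem}

\begin{proof}
Let $P$ be the norm of $\fp$. Under the perfect pairing $(h,y)\mapsto(hy)[\fp]$ on $A/P$, the annihilator of $A_{<k}$ is $A_{<n}$. Let $\tau(h)$ be the coefficient of $T^{k-1}$ in $h$. Detecting the conditions $\nu_\fp(\alpha_i)-T^n\in A_{<n}$ with characters gives
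\begin{equation}\label{eq:fourier}
N_\ba(n,k)=q^{-jk}\sum_{h_1,\ldots,h_j\in A_{<k}}\psi\Big(-\sum_i\tau(h_i)\Big)\sum_\fp\psi(\gamma[\fp]),\qquad\gamma=\sum_ih_i\alpha_i.
\end{equation}
Proposition \ref{prop:primes} bounds the terms with $\gamma\notin K$.

If $\gamma\in K$, then $\gamma=w/f_d$ with $w\in A$ and $\deg w\le k+O(1)$. We have $\nu_\fp(\gamma)=(w+zP)/f_d$, where $zP\equiv-w\pmod{f_d}$ and $\deg z<\deg f_d$. Hence $\gamma[\fp]$ is the coefficient of $T^{-1}$ in $z/f_d$, which depends only on $w$ and $P$ modulo $f_d$. Apply the Chebotarev theorem to the compositum of the splitting field and the Carlitz cyclotomic field of conductor $f_d$. It gives
$$m\sum_\fp\psi(\gamma[\fp])=\chi_w(m)q^m+O(q^{m/2}),$$
where $\chi_w$ is periodic and depends only on $w\bmod f_d$. Inserting these main terms in (\ref{eq:fourier}) defines $\pi_\ba$. For an independent pair, only $h_1=h_2=0$ contributes.
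\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We start from
$$\deg L_f(n)=c_f(dn+\deg f_d)q^n-\sum_P(c_f\alpha_P-\beta_P)\deg P.$$
By \cite[\S\S2--3]{EL} we have $\rho_f(P^k)\ll1$, $\beta_P\ll n/\deg P$ and
$$\alpha_P=q^n\sum_{k\ge1}\rho_f(P^k)|P|^{-k}+O(n/\deg P).$$
We use these estimates for $\deg P\le n/2$. For larger $P$, Lemma \ref{lem:square} lets us replace $c_f\alpha_P-\beta_P$ by $\vartheta_P$, with total error $O(C^nq^{n/2})$. The same estimates show that $L_f(n)$ and its radical differ in degree by $O(C^nq^{n/2})$. Note that $\lambda_P=q^n\rho_f(P)/|P|$ when $\deg P\le n$.

The Galois group is transitive on the roots, so its elements fix one root on average. The Chebotarev theorem therefore gives periodic functions $a_f,b_f$ with
\begin{align*}
\sum_{\deg P\le n}\deg P\sum_{k\ge1}\frac{\rho_f(P^k)}{|P|^k}&=n+a_f(n)+O(q^{-n/2}),\\
\sum_{\deg P\le n,\ \rho_f(P)>0}\deg P&=b_f(n)q^n+O(q^{n/2}).
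\end{align*}
It follows that
\begin{multline*}
\deg L_f(n)=c_f(d-1)nq^n+\big(c_f\deg f_d-c_fa_f(n)+b_f(n)\big)q^n\\
-\sum_{\deg P>n}\vartheta_P\deg P+O(C^nq^{n/2}).
\end{multline*}

Let $\ba$ run over representatives of the Galois orbits of ordered $j$-tuples of distinct roots. For large $P$, the ordered $j$-tuples of distinct roots of $f$ in $A/P$ correspond to the simple places above $P$ in the fields $K(\ba)$. Hence
$$\sum_{\deg P=n+k}\binom{\lambda_P}j=\frac1{j!}\sum_\ba N_\ba(n,k).$$
Put $\pi_j=\frac1{j!}\sum_\ba\pi_\ba$ and $\pi=c_f\pi_1+\sum_{j=1}^d(-1)^j\pi_j$. Inclusion--exclusion and Lemma \ref{lem:medium} give
\begin{equation}\label{eq:theta}
\sum_{\deg P=n+k}\vartheta_P\deg P=\pi(n,k)q^{n+k}+O(nq^{(1-\eta_1/2)n}),\qquad1\le k\le\delta_1n.
\end{equation}
For $k>k_0$, Lemma \ref{lem:indep} bounds the left side by a constant times $(n+k)\sum N_\ba(n,k)$, summed over the independent pairs. Fix $k$ and let $n\to\infty$ in a residue class modulo the period. This shows that $0\le\pi(n,k)\ll q^{-2k}$, uniformly in $n$ and $k$. We may therefore define the periodic function
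\begin{equation}\label{eq:B}
B_f(n)=c_f\deg f_d-c_fa_f(n)+b_f(n)-\sum_{k\ge1}q^k\pi(n,k).
\end{equation}
Sum (\ref{eq:theta}) over $k\le\delta_1n$, and use Proposition \ref{prop:tail} for the larger primes. The total error is $O(C^nq^{(1-\delta_1)n})$. For $q$ large in terms of $d$, this proves the theorem with $\delta=\delta_1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Sd}]
Since $p\nmid d$, comparing coefficients of $X^{d-1}$ shows that $V_f=0$. The splitting field has constant field $\F_q$, so $a_f$ is constant. Counting permutations with a fixed point gives $b_f=\frac q{q-1}\sum_{j=1}^d(-1)^{j-1}/j!$.

For each $j$ there is one orbit of $j$-tuples. If $\sum_{i=1}^dh_i\alpha_i\in K$ with $h_i\in A$, then applying transpositions shows that all the $h_i$ are equal. For $j<d$ only the zero vector contributes to the main term of (\ref{eq:fourier}), so $\pi_j=q^{-jk}/j!$. For $j=d$ the main term is a multiple of $\sum_{h\in A_{<k}}\psi(-d\,\tau(h))=0$. Substituting in (\ref{eq:B}) gives the formula.
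\end{proof}

\section{The estimate for arbitrary $q$}\label{sec:allq}

Now $q$ is arbitrary, $L$ is the splitting field of $f$, and $\mathcal O$ is the integral closure of $A$ in $L$. For $y\in L$, let $\mathrm{ht}(y)$ be the degree of its polar divisor.

\begin{prop}\label{prop:gcd}
Fix $\alpha,\beta\in\mathcal O$, and suppose that $\alpha-\sigma\alpha$ and $\beta-\sigma\beta$ are linearly independent over $K$ for some $\sigma\in\mathrm{Gal}(L/K)$. Then the finite places of $L$ at which both $\alpha$ and $\beta$ are congruent to elements of $A_{<n+1}$ have total degree $O(\sqrt{n\log n}\,q^n)$.
\end{prop}

\subsection{Carlitz polynomials and Hasse derivatives}
Put $t_i=T^{q^i}$. The $N$-th Carlitz polynomial is
\begin{equation}\label{eq:EN}
E_N(X)=\sum_{i=0}^N\frac{X^{q^i}}{\prod_{0\le l\le N,\ l\ne i}(t_i-t_l)}.
\end{equation}
For $Q\in A$, the value $E_N(Q)$ is the divided difference of $Q$ at $t_0,\ldots,t_N$. So $E_N$ vanishes on $A_{<N}$, and
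$$E_N(X)=\frac{\prod_{Q\in A_{<N}}(X-Q)}{\prod_{l<N}(t_N-t_l)},\qquad E_{N+1}=\frac{E_N^q-E_N}{t_{N+1}-T}.$$
Put $u=E_N(\alpha)$ and $v=E_N(\beta)$. The product formula for $E_N$ gives $\mathrm{ht}(u),\mathrm{ht}(v)\ll Nq^N$.

Let $\mathcal D:L\to L[[\tau]]$, $y\mapsto\sum_ay^{(a)}\tau^a$, be the $\F_q$-homomorphism with $y^{(0)}=y$ and $\mathcal DT=T+\tau$. At an unramified finite place, the Hasse derivative $y\mapsto y^{(a)}$ preserves regularity and raises the order of a pole by at most $a$. At each of the finitely many other places it lowers valuations by $O(a)$, by Eisenstein's theorem. Hence $\mathrm{ht}(y^{(a)})\ll(a+1)(\mathrm{ht}(y)+1)$.

\subsection{A non-vanishing lemma}

\begin{lem}\label{lem:nonzero}
Under the hypothesis of Proposition \ref{prop:gcd} there is $c>0$ such that the following holds for large $N$. Let $\mu,\kappa\ge1$ be integers with $\mu\le q^\kappa$ and $\mu\kappa\le cN$. Let
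$$0\ne\Phi\in\F_q[T,T',U_0,\ldots,U_{\mu-1},V_0,\ldots,V_{\mu-1}]$$
have total degree less than $q^\kappa$. Then $\Phi$ does not vanish at $T'=t_N$, $U_a=u^{(a)}$, $V_a=v^{(a)}$.
\end{lem}

\begin{proof}
Put $M=2\mu\kappa$ and $N'=N+\kappa$. Let $\mathcal A$ be the $L$-span of the $M$ monomials $U_a^{q^k},V_a^{q^k}$ with $a<\mu$ and $k<\kappa$. A hat denotes evaluation at the point in the statement. We will find a basis of $\mathcal A$ whose values have widely separated pole orders at a suitable place.

\emph{Step 1: linear forms on $\mathcal A$.} Define $R_{a,k}\in K(t)$ by
$$\sum_aR_{a,k}(t)\tau^a=\prod_{l<k}(t-t_l)\prod_{N+k<l\le N'}(t-t_l)\prod_{l<\kappa}\Big(1-\frac{\tau^{q^l}}{t-t_{l+k}}\Big)^{-1}.$$
At $t=t_k$, the function $R_{a,k}$ has order exactly $-a$, while every $R_{a',k'}$ with $k'>k$ vanishes. So the $R_{a,k}$ are linearly independent over $L$. For $2\kappa\le j\le N'$ define $L$-linear forms $c_j$ on $\mathcal A$ by
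$$c_j(U_a^{q^k})=(\alpha-\sigma\alpha)^{q^j}R_{a,k}(t_j),\qquad c_j(V_a^{q^k})=(\beta-\sigma\beta)^{q^j}R_{a,k}(t_j).$$

Let $0\ne Z\in\mathcal A$. After clearing the denominator $\prod_{l<2\kappa}(t-t_l)^\mu$, the equation $c_j(Z)=0$ becomes
$$(\alpha-\sigma\alpha)^{q^j}R_1(t_j)+(\beta-\sigma\beta)^{q^j}R_2(t_j)=0,$$
where $R_1,R_2\in L[t]$ have degree $O(M)$ and are not both zero. The left side is the value of one element of $\mathcal O\otimes_{\F_q}L$ at the point $y\otimes w\mapsto y^{q^j}w$. This element is nonzero by the hypothesis on $\sigma$. As $j$ varies, these points are distinct and visit the components of $\operatorname{Spec}(\mathcal O\otimes L)$ cyclically. On a component where the element is nonzero, it has $O(M)$ zeros. So there is $N_0\le N$ with $N'-N_0=O(M)$ such that every $Z\ne0$ has $c_j(Z)\ne0$ for some $j\ge N_0$. Let $j(Z)$ be the largest such $j$.

\emph{Step 2: a basis.} Order the $M$ monomials by degree. Let $Z_i$ be the $i$-th monomial plus a combination of earlier ones, chosen so that $j_i=j(Z_i)$ is minimal. By minimality the $j_i$ are distinct. By Cramer's rule we may take the coefficients of $Z_i$ to be quotients of minors of the matrix of the forms $c_j$, $N_0\le j\le N'$.

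Put $T'=t_N$, and write $\Phi$ as a combination of products of the $Z_i$, each product having degree less than $q^\kappa$. If a product contains $Z_i^q$, then $Z_i^q$ lies in $\mathcal A$ and is a combination of basis elements of no larger degree. Substituting this combination lowers the number of factors and does not raise the degree. As in the Poincar\'e--Birkhoff--Witt theorem, after at most $q^\kappa$ rounds we reach
\begin{equation}\label{eq:pbw}
\Phi|_{T'=t_N}=\sum_{e\in\{0,\ldots,q-1\}^M}\phi_e\prod_iZ_i^{e_i},\qquad\phi_e\in L.
\end{equation}
Some $\phi_e$ is nonzero, because $\deg_T\Phi<q^N$.

\emph{Step 3: a place.} Say that an element has \emph{size} $h$ if it is a sum of products $yw^{q^{N_0}}$ with $y,w\in H^0(h(T)_\infty)$. Sums preserve size, and sizes add under multiplication. Call an element of $L$ \emph{controlled} if it is a quotient of two elements of size $q^{O(M)}$.

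The elements $T$ and $t_N$ and the entries of the matrix in Step 2 are controlled, with a common denominator. The coefficients of the $Z_i$, the values $c_{j_i}(Z_i)$ and the $\phi_e$ are rational functions of them of degree $M^{O(1)}q^{O(\kappa)}$. So these $q^{O(M)}$ quantities are controlled as well.

Let $\phi=\sum_iy_iw_i^{q^{N_0}}\ne0$ have size $h=q^{O(M)}$. We may take the $y_i$ independent over the constant field of $L$, and $w_1\ne0$. Let $\fl$ be a finite place other than the $O(h)$ zeros of $w_1$. In the completion at $\fl$ we have $\phi\equiv\sum_i\bar w_iy_i\pmod{\fl^{q^{N_0}}}$, with constants $\bar w_i$ and $\bar w_1\ne0$. The right side is a nonzero section of $h(T)_\infty$ over a constant extension, so its order is $O(h)$. For small $c$ this is less than $q^{N_0}$, and hence $0\le v_\fl(\phi)\ll h$.

By the Chebotarev theorem, for some $s=2N/3+O(1)$ there are $\gg q^s/s$ unramified places $\fl$, above primes of degree $s$, with $(\sigma y)^{q^s}\equiv y\pmod\fl$ for all $y\in\mathcal O$. If $c$ is small, we can choose one at which all the nonzero quantities listed above satisfy $|v_\fl|\le B$, where $B=q^{O(M)}$. We may assume $B\ge2q^{3\kappa}$ and $N'<2s$.

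\emph{Step 4: poles at $\fl$.} Put $d_i=\prod_{0\le l\le N',\,l\ne i}(t_i-t_l)$. Among the differences of $t_0,\ldots,t_{N'}$, the only non-units at $\fl$ are $\pm(t_{i+s}-t_i)$, of valuation $q^i$.

For $i\ge\kappa$, the map $\mathcal D$ fixes $q^i$-th powers modulo $\tau^\mu$. Applying $\mathcal D$ to (\ref{eq:EN}) and raising to the power $q^k$ gives
$$(u^{(a)})^{q^k}=\sum_{i=2\kappa}^{N'}\frac{\alpha^{q^i}R_{a,k}(t_i)}{d_i}+\mathcal E.$$
Here $\mathcal E$ comes from the terms of (\ref{eq:EN}) with $i<2\kappa-k$, and $v_\fl(\mathcal E)\ge-2q^{2\kappa}$. In the sum, the terms with $s\le i<s+2\kappa$ have valuation at least $-2q^{3\kappa}$. Those with $N'-s<i<s$ are integral.

The other terms form pairs $i$ and $j=i+s$. Modulo $\fl^{q^i}$ we have $t_i\equiv t_j$ and $\alpha^{q^i}\equiv(\sigma\alpha)^{q^j}$. The units $d_i/(t_i-t_j)$ and $d_j/(t_j-t_i)$ are also congruent, as are the integral elements $R_{a,k}(t_i)$ and $R_{a,k}(t_j)$. So the pair sums to $c_j(U_a^{q^k})/d_j$ plus an integral element. The same holds for $v$. By linearity,
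$$v_\fl\Big(\widehat Z_i-\sum_{j=s+2\kappa}^{j_i}\frac{c_j(Z_i)}{d_j}\Big)\ge-2B.$$
In this sum $v_\fl(d_j)=q^{j-s}$ and $v_\fl(c_j(Z_i))\ge-B$, while $v_\fl(c_{j_i}(Z_i))\le B$. For small $c$ we have $MB=o(q^{N_0-s})$, so $v_\fl(\widehat Z_i)=-q^{j_i-s}+O(B)$.

The value of a nonzero term of (\ref{eq:pbw}) therefore has valuation
$$-\sum_ie_iq^{j_i-s}+O(MB).$$
By uniqueness of base $q$ expansions, these sums are distinct multiples of $q^{N_0-s}$. So the valuations are distinct, and $\widehat\Phi\ne0$.
\end{proof}

\subsection{The auxiliary function}

\begin{proof}[Proof of Proposition \ref{prop:gcd}]
Put
$$J=\lceil4\log_qn\rceil,\quad N=n+1-J,\quad\kappa=\lceil6\log_qn\rceil,\quad\mu=\lfloor cN/\kappa\rfloor,\quad D=\lceil6\sqrt\mu\rceil.$$
Define polynomials in $T,T',X$ by $G_0=X$, $b_0=1$ and
$$G_{j+1}=G_j^q-b_j^{q-1}G_j,\qquad b_{j+1}=\big((T')^{q^{j+1}}-T\big)b_j^q.$$
The recurrence for $E_N$ shows that $G=G_J$ satisfies
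$$G(T,t_N,E_N(X))=b_J(T,t_N)E_{n+1}(X).$$
The polynomial $G$ is monic of degree $q^J$ in $X$. Give $T$ and $T'$ weight $1$, and $X$ weight $J$. By induction $b_j$ has weight $jq^j$, and $G$ has weight $Jq^J$.

Let $\mathcal R=\F_q[T,T',U_a,V_a:1\le a<\mu]$. In $\mathcal R[U_0,V_0,\tau]$ consider the ideal
$$\mathcal I=\Big(\tau^\mu,\ G\big(T+\tau,T',\textstyle\sum_{a<\mu}U_a\tau^a\big),\ G\big(T+\tau,T',\sum_{a<\mu}V_a\tau^a\big)\Big).$$
We look for a nonzero $\Phi\in\mathcal I$ that does not involve $\tau$.

The quotient by $\mathcal I$ is spanned over $\mathcal R$ by the $\mu q^{2J}$ monomials $\tau^lU_0^iV_0^j$ with $l<\mu$ and $i,j<q^J$. Reduce to this form the monomials $U_0^iV_0^j$ with $i,j<Dq^J$. Reduction does not increase weight, so the resulting coefficients have degree less than $H=2DJq^J$ in $T,T'$. They have degree less than $\mu$ in the other variables of $\mathcal R$, because each occurrence of these is accompanied by a factor $\tau$.

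Take $\Phi$ to be a combination of these $D^2q^{2J}$ monomials, with coefficients in $\mathcal R$ of degree less than $H$ in each of $T,T'$ and less than $\mu^2$ in each other variable. Requiring that $\Phi$ reduce to zero is a homogeneous linear system over $\F_q$. The ratio of equations to unknowns is at most
$$\frac{4\mu}{D^2}\Big(1+\frac1\mu\Big)^{2\mu}<\frac{30\mu}{D^2}<1.$$
So there is a nonzero solution. Its total degree is $O(n^5)$, which is less than $q^\kappa$. Lemma \ref{lem:nonzero} gives $\widehat\Phi\ne0$. Since $\mu^4\le q^J$, we also have
$$\mathrm{ht}(\widehat\Phi)\ll Hq^N+Dq^JNq^N+\mu^4Nq^N\ll Dnq^n.$$

The places above primes of degree at most $n+1$ have total degree $O(q^n)$. Let $\fp$ be any other place counted in the proposition. It is unramified, $u$ and $v$ are regular there, and $E_{n+1}(\alpha)$ and $E_{n+1}(\beta)$ vanish there. So $y_1=G(T,t_N,u)$ and $y_2=G(T,t_N,v)$ vanish at $\fp$.

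Since $\Phi\in\mathcal I$, the element $\widehat\Phi$ is a combination of $\tau^\mu$, $\mathcal Dy_1$ and $\mathcal Dy_2$, with coefficients that are power series in $\tau$ integral at $\fp$. The completed local ring is $\F_\fp[[T-\xi]]$, where $\xi$ is the residue of $T$. Substitute $\tau=\xi-T$. By Taylor's formula, $\mathcal Dy_i$ becomes the constant term of $y_i$, which is zero. Hence $v_\fp(\widehat\Phi)\ge\mu$.

The total degree of these places is therefore at most $\mathrm{ht}(\widehat\Phi)/\mu\ll nq^n/\sqrt\mu$. Since $\mu\asymp n/\log n$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:allq}]
We first show that every independent pair $\alpha,\beta$ admits a $\sigma$ as in Proposition \ref{prop:gcd}. Suppose not. Then each map $n_\sigma=\sigma-1:K\alpha+K\beta\to L$ has rank at most one, and so does $n_\sigma-n_\rho=\rho\,n_{\rho^{-1}\sigma}$. Hence any two nonzero $n_\sigma$ have the same kernel or the same image.

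By independence, the $n_\sigma$ have no common nonzero kernel vector. So two nonzero ones have different kernels, and therefore a common image $K\theta$. Any other nonzero $n_\sigma$ differs in kernel from one of these two, so its image is also $K\theta$. Thus all the roots lie in $\alpha+K\theta$, and their differences are proportional. The hypothesis then gives $p\nmid d$. The mean of the roots lies in both $K$ and $\alpha+K\theta$, so $1,\alpha,\beta\in K+K\theta$. This contradicts independence.

By the proof of the upper bound in \cite[\S3]{EL},
$$\deg L_f(n)=c_f(d-1)nq^n-\sum_{\deg P>n+\deg f_d}(c_f\alpha_P-\beta_P)\deg P+O(q^n).$$
Each summand is $O(\deg P)$ and vanishes unless $P$ is repeated. The primes of degree at most $n+k_0$ contribute $O(q^n)$. By Lemma \ref{lem:indep}, every larger repeated prime lies below a place at which the two roots of an independent pair $\alpha,\beta$ are congruent to elements of $M_n$. Proposition \ref{prop:gcd}, applied to $f_d\alpha$ and $f_d\beta$ with $n+\deg f_d$ in place of $n$, bounds the total degree of these primes by $O(\sqrt{n\log n}\,q^n)$.
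\end{proof}

\end{document}
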